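\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{Keylemma}[subsection]{Key Lemma}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{example}[subsection]{Example}

\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\XX}{\mathcal X}
\newcommand{\GG}{\mathcal G}
\newcommand{\PP}{\mathcal P}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}

\title{A Bertini theorem for ordinary varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a general hypersurface section of large degree of an ordinary
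smooth projective variety is again ordinary in the sense of Bloch and Kato, in
every positive characteristic and every dimension. More precisely, we show that
general complete intersections of dimension $r$ and large multidegree in a smooth
projective variety $X$ are ordinary if and only if $H^q(X,B^j_X)=0$ for
$q+j\le r$, where $B^j_X$ is the sheaf of locally exact $j$-forms. In large
degree, this extends Illusie's theorem on complete intersections in projective
space to every smooth projective ambient variety for which it can hold.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

Let $X$ be a smooth projective variety over $k$, and write $B^j_X$ for its sheaf
of locally exact $j$-forms. One calls $X$ {\it ordinary} if
\begin{equation}\label{ord}
H^q(X,B^j_X)=0\qquad\text{for all $q$ and $j$.}
\end{equation}
For curves and abelian varieties this is the classical notion. When the
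crystalline cohomology of $X$ is torsion free, it says that the Newton polygon
equals the Hodge polygon in every degree \cite[\S7]{BK}.

Illusie proved that a general complete intersection in projective space is
ordinary \cite{Illusie}. His theorem leaves open a basic question: {\it if $X$ is
ordinary, is a general hypersurface section of $X$ of large degree ordinary?} In
this paper we show that it is, with no restriction on $p$ or on the dimension;
see Corollary \ref{Bertini}. In fact we determine {\it exactly} when general
complete intersections of dimension $r$ and large multidegree in $X$ are
ordinary: the vanishing (\ref{ord}) must hold for $q+j\le r$, and nothing else is
needed. See Theorem \ref{main}.

Much of the earlier work concerns the Hasse--Witt matrix, which controls only the
sheaf $B^1$ and its dual. Miller proved that it is invertible for a general
hypersurface in projective space \cite{Miller}. Adolphson and Sperber gave a
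short proof \cite{AS}, which Huang, Lian, Yau and Yu extended to toric varieties
\cite{HLYY}. Koblitz considered sections of other projective varieties and
obtained an asymptotic result \cite{Koblitz}. Results about {\it all} slopes,
such as those of Illusie and of Wan \cite{Wan}, rest on explicit equations, or on
degeneration to pieces already known to be ordinary. An arbitrary ordinary variety
offers neither: it contains no ample divisor known in advance to be ordinary.

Our approach resembles the computation, by Smith and Vraciu, of the $F$-pure
threshold of a generic form \cite[\S4]{SV}. They write
$f^{pM+\alpha}=(f^M)^pf^\alpha$ and use that the first factor involves the
coefficients of $f$ only through their $p$-th powers. When the coefficients are
independent, it cannot interfere with the second factor. A question about
Frobenius thus becomes a question about products, which is settled by exhibiting
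one term that does not cancel. Our proof has two analogous steps. As there are no
monomials on $X$, we separate off the Frobenius part by {\it differentiating} in
the coefficients of $f$. This shows that if the generic hypersurface is not
ordinary, then a certain cup product of coherent cohomology classes vanishes
(Proposition \ref{relation}). We then let $f$ degenerate to a product of many
forms. The term that does not cancel is a simple pole, which appears when
$\dim X+1$ of the factors acquire a common zero (Key Lemma \ref{key}).

Several ideas are borrowed. The degeneration in Section 4 refines the one
in \cite{Illusie}. Lemma \ref{Lie} is a form of the horizontality of the
conjugate filtration \cite{Katz}. Our use of Macaulay's growth bound follows
Green's work on Noether--Lefschetz loci \cite{Green}, and Section 7 uses
complexes of vectors in general position in the manner of Suslin \cite{Suslin}.

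In the last section we show that the hypothesis of large degree cannot be dropped.


\section{Preliminaries on ordinary varieties}

Let $X$ be smooth and projective of pure dimension $N$ over a field of
characteristic $p$. Differentials are always relative to the base. The sheaves
$B^j_X=d\Omega^{j-1}_X$ are locally free on the Frobenius twist $X'$, whose
underlying space is that of $X$, and they commute with base change in smooth
families. In particular, ordinarity is an open condition.

Given an ample line bundle $A$, a {\it hypersurface of degree $d$} is a member of
$|A^d|$. The {\it generic} one is the one defined over the function field of the
space of sections. By openness, it is ordinary if and only if a general one is.

\begin{definition}
We say that $X$ is {\bf ordinary through degree $r$} if $H^q(X,B^j_X)=0$ whenever
$q+j\le r$.
\end{definition}

For a simple normal crossing divisor $Y=\sum_{i\in I}D_i$, put
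$D_J=\bigcap_{i\in J}D_i$ and
$$
\Omega^j_{X,Y}=\Omega^j_X(\log Y)(-Y),\qquad B^j_{X,Y}=d\Omega^{j-1}_{X,Y}.
$$
We collect the standard facts that we need.

\begin{prop}\label{basic}
With notation as above:
\begin{enumerate}
\item The inverse Cartier operator gives exact sequences
$$0\to\Omega^j_{X',Y'}\to\Omega^j_{X,Y}/B^j_{X,Y}\xrightarrow{\ d\ }B^{j+1}_{X,Y}\to0.$$
\item Restriction gives an exact sequence
$$0\to\Omega^j_{X,Y}\to\Omega^j_X\to\bigoplus_{|J|=1}\Omega^j_{D_J}\to
\bigoplus_{|J|=2}\Omega^j_{D_J}\to\cdots,$$
and likewise with $B^j$ in place of $\Omega^j$.
\item For $1\le j\le N$, the spaces $H^q(X,B^j_X)$ and $H^{N-q}(X,B_X^{N+1-j})$
are dual.
\item We have $\chi(B^j_X)=0$, and the map $H^N(X,B^N_X)\to H^N(X,\omega_X)$ is zero.
\end{enumerate}
\end{prop}

\begin{proof}
In \'etale coordinates, the de Rham complexes involved are direct sums over
monomials, and (1) and (2) can be checked one monomial at a time; see also
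\cite[4.2]{DI}. Statement (3) is Serre duality for the perfect pairing
$B^j_X\times B^{N+1-j}_X\to\omega_{X'}$ that sends $(d\alpha,\beta)$ to the
Cartier image of $\alpha\wedge\beta$ \cite[1.7]{Milne}. By (1),
$\chi(B^j_X)+\chi(B^{j+1}_X)=0$, and $B^0_X=0$. Finally, the Cartier map
$H^N(\omega_X)\to H^N(\omega_{X'})$ is onto, hence bijective. This gives (4).
\end{proof}

\begin{lemma}\label{Lef}
Given $X$ and $A$, there is an integer $e_0$ with the following property. Let $W$
be obtained from $X$ by taking zero or more successive smooth hypersurface
sections of degrees at least $e_0$, and let $Y\subset W$ be one more such section.
Then
$$H^q(\Omega^j_{W,Y})=H^q(B^j_{W,Y})=0\qquad\text{for } q+j<\dim W.$$
So $H^q(W,B^j_W)\to H^q(Y,B^j_Y)$ is bijective for $q+j<\dim Y$ and injective for
$q+j=\dim Y$.
\end{lemma}

\begin{proof}
By Serre vanishing and duality, we can choose $e_0$ so that for $W=X$,
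\begin{equation}\label{KN}
H^q(W,\Omega^j_W\otimes A^{-e})=0\qquad\text{for } q+j<\dim W \text{ and } e\ge e_0.
\end{equation}
The restriction and conormal sequences show, by induction on $j$, that (\ref{KN})
passes from $W$ to $Y$. Now $\Omega^j_{W,Y}$ is an extension of
$\Omega^{j-1}_Y(-Y)$ by $\Omega^j_W(-Y)$, which gives the first vanishing. The
second follows by induction on $j$ from Proposition \ref{basic} (1).
\end{proof}

For a smooth divisor $Y\subset X$, we write $n=N-1$ and
$$K^j(Y)=H^{n-j}(Y,B^j_Y),\qquad 1\le j\le n.$$
These spaces measure the failure of ordinarity:

\begin{cor}\label{defect}
Suppose that $X$ is ordinary through degree $N-1$, and that $Y$ is smooth of
degree at least $e_0$. Then $Y$ is ordinary if and only if every $K^j(Y)$ is zero.
Moreover $\dim K^j(Y)=\dim K^{N-j}(Y)$.
\end{cor}

\begin{proof}
By Lemma \ref{Lef} and duality, $H^q(Y,B^j_Y)=0$ unless $q+j$ is $n$ or $n+1$. The
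space $H^{n-j+1}(Y,B^j_Y)$ is dual to $K^{N-j}(Y)$, and $\chi(B^j_Y)=0$.
\end{proof}


\section{The general complete intersection}

We can now say which varieties have ordinary sections.

\begin{theorem}\label{main}
Let $X$ be a smooth connected projective variety of dimension $N$ over $k$, let
$A$ be an ample line bundle, and let $1\le r<N$. The following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is ordinary through degree $r$.
\item[(b)] There is an integer $d_0$ such that, for all
$d_1,\dots,d_{N-r}\ge d_0$, the intersection of general hypersurfaces of degrees
$d_1,\dots,d_{N-r}$ in $X$ is ordinary.
\end{enumerate}
\end{theorem}

\begin{cor}\label{Bertini}
If $X$ is ordinary, then a general member of $|A^d|$ is ordinary for all
sufficiently large $d$.
\end{cor}

\begin{example}
The variety $X$ need not itself be ordinary. In projective space, Bott's formula
shows that Lemma \ref{Lef} holds with $e_0=1$. So {\it every} smooth hypersurface
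$X\subset\mathbb P^{N+1}$ is ordinary through degree $N-1$, and its general
sections of large degree are ordinary, however special $X$ may be.
\end{example}

We prove Theorem \ref{main} by induction on $r$. The inductive step is the
following statement.

\begin{theorem}\label{step}
Let $X$ be a smooth connected projective variety of dimension $N\ge2$ over $k$,
with a very ample line bundle $\OO(1)$. Assume that:
\begin{enumerate}
\item[(I)] $X$ is ordinary through degree $N-1$;
\item[(II)] Lemma \ref{Lef} holds for $(X,\OO(1))$ with $e_0=1$;
\item[(III)] the generic intersection of two or more hypersurfaces, of any
positive degrees, is ordinary.
\end{enumerate}
Then for every sufficiently large $a$, the generic hypersurface of degree $am$ is
ordinary for all but finitely many $m$.
\end{theorem}

The deduction uses Proposition \ref{degen} (1), which is proved independently in
the next section.

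\begin{proof}[Proof that Theorem \ref{step} implies Theorem \ref{main}]
Lemma \ref{Lef} shows that (b) implies (a), so assume (a). Statement (b) is
trivial for $r=0$. By induction, there is $e\ge e_0$ such that $A^d$ is very ample
for $d\ge e$, and generic complete intersections of dimension less than $r$ with
all degrees at least $e$ are ordinary.

Put $c=N-r$. Call a tuple $(d_1,\dots,d_c)$ of integers $d_i\ge e$ {\it good} if
the corresponding generic complete intersection is ordinary. Apply Proposition
\ref{degen} (1) on the intersection of $c-1$ of the hypersurfaces. It shows that
if two good tuples differ in at most one entry, then adding them in that entry
gives a good tuple. So it suffices to treat the finitely many choices of
$d_1,\dots,d_{c-1}$ in the interval $[e,2e)$.

Fix one such choice, and let $W$ be the corresponding geometric generic
intersection, with $W=X$ if $c=1$. It satisfies (I), (II) and (III) with
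$\OO(1)=A^b$, for any $b\ge e$. Apply Theorem \ref{step} with $b=e$ and with
$b=e+1$, taking the two values of $a$ and the two values of $m$ to be four
distinct large primes. This gives two coprime good values of $d_c$. By additivity,
every large value of $d_c$ is good.
\end{proof}


\section{Degeneration to a union of hypersurfaces}

In this section $X$ is smooth, projective and geometrically connected of dimension
$N=n+1\ge2$ over a field $E$ of characteristic $p$.

\begin{notation}\label{pairing}
Let $Y=\sum_{i\in I}D_i$ be a simple normal crossing divisor such that $D_J$ is
ordinary whenever $|J|\ge2$. By Proposition \ref{basic} (2), restriction
identifies $H^{n-j}(B^j_X/B^j_{X,Y})$ with $\bigoplus_iK^j(D_i)$. The connecting
map, followed by the inclusion of exact forms, gives
$$\gamma:\ \bigoplus_{i\in I}K^j(D_i)\longrightarrow H^{N-j}(X,\Omega^j_{X,Y}).$$
The wedge product sends $\Omega^j_{X,Y}\otimes\Omega^{N-j}_{X,Y}$ to
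$\omega_X(-Y)$. For $\bu\in\bigoplus K^j(D_i)$ and $\bv\in\bigoplus K^{N-j}(D_i)$,
we set
$$\langle\bu,\bv\rangle_Y=\gamma(\bu)\cup\gamma(\bv)\ \in\ H^N(X,\omega_X(-Y)).$$
This applies in particular when $Y$ is smooth. The construction is compatible with
deleting components. So if $\langle\bu,\bv\rangle_Y=0$, the same relation holds
after some of the $D_i$, and the corresponding entries of $\bu$ and $\bv$, are
removed.
\end{notation}

\begin{prop}\label{degen}
Let $f$ and $h$ be sections of the same line bundle, with divisors
$Y=D_1+\dots+D_m$ and $H$. Suppose that $Y+H$ has simple normal crossings, and
that every intersection of two or more of $D_1,\dots,D_m,H$ is ordinary. Then the
divisor $Y_\epsilon=\{f=\epsilon h\}$ over $E(\epsilon)$ is smooth, and:
\begin{enumerate}
\item $\dim H^q(Y_\epsilon,B^j_{Y_\epsilon})\le\sum_i\dim H^q(D_i,B^j_{D_i})$ for
all $q$ and $j$.
\item There are canonical subspaces $L^j\subset\bigoplus_iK^j(D_i)$, with
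$L^j\ne0$ whenever $K^j(Y_\epsilon)\ne0$. If $\langle\ ,\ \rangle_{Y_\epsilon}$
vanishes on $K^j(Y_\epsilon)\times K^{N-j}(Y_\epsilon)$, then
$\langle L^j,L^{N-j}\rangle_Y=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R=E[\epsilon]_{(\epsilon)}$, and let $\mathcal Y\subset X_R$ be defined by
$f=\epsilon h$. Consider the $R$-linear logarithmic de Rham complex
$$
\mathcal E^j=\Big(\bigwedge\nolimits^j\frac{\Omega^1_X(\log(Y+H))}
{\langle d\log(f/h)\rangle}\Big)(-H)\otimes_{\OO_X}\OO_{\mathcal Y},
\qquad\text{and put}\qquad \mathcal B^j=d\mathcal E^{j-1}.
$$
Near a point of $Y$, choose \'etale coordinates with $f/h=x_1\cdots x_s/z$. Here
$z$ is a coordinate if the point lies on $H$, and $z=1$ otherwise. Then
$\mathcal Y$ is given by $x_1\cdots x_s=\epsilon z$, so $Y_\epsilon$ is smooth. On
this model, $\mathcal E^\bullet$ is a direct sum indexed by the monomials $\mu$ in
the coordinates that are divisible by $z$ but not by $x_1\cdots x_s$. Each summand
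is an exterior algebra over $R$ with differential $d\log\mu\wedge(-)$, and is
defined over $\mathbb F_p$. So $\mathcal B^j$ is flat over $R$ and its formation
commutes with passage to either fiber.

\medskip\noindent{\bf The two fibers.}
The generic fiber of $\mathcal E^\bullet$ is
$\Omega^\bullet_{Y_\epsilon,Y_\epsilon\cap H}$. The strata of $Y_\epsilon\cap H$
are the ordinary varieties $D_J\cap H$. So by Proposition \ref{basic} (2), the
generic fiber of $\mathcal B^j$ has the same cohomology as $B^j_{Y_\epsilon}$.

Filter the special fiber by the subcomplexes of sections vanishing on all $D_J$
with $|J|=c+1$, for $c=1,2,\dots$. Locally, this filters the monomials $\mu$ by
the size of $J=\{i: x_i\nmid\mu\}$. The graded pieces are the complexes
$\mathcal E^\bullet|_{D_J}(-\sum_{i\notin J}D_i)$. Taking residues along the $D_i$
with $i\in J$ filters each of these further, with graded pieces
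$$
\Omega^{\bullet-l}_{D_J,\partial}\otimes\bigwedge\nolimits^l\big(E^J/E\cdot(1,\dots,1)\big),
$$
where $\partial$ is the divisor cut on $D_J$ by $H$ and the remaining $D_i$. Both
filtrations split locally as filtrations of complexes, so they induce
corresponding filtrations on exact forms. For $|J|\ge2$ the sheaves
$B^\bullet_{D_J,\partial}$ have no cohomology. For $|J|=1$ only $l=0$ occurs.
Hence the inclusion
\begin{equation}\label{incl}
\bigoplus_iB^j_{D_i,\partial}\ \subset\ \mathcal B^j/\epsilon\mathcal B^j
\end{equation}
is an isomorphism on cohomology, and the left side has the cohomology of
$\bigoplus_iB^j_{D_i}$. Semicontinuity now gives (1).

Define $L^j$ to be the image of $H^{n-j}(\mathcal B^j)$ in
$H^{n-j}(\mathcal B^j/\epsilon\mathcal B^j)=\bigoplus K^j(D_i)$. This image is
$H^{n-j}(\mathcal B^j)/\epsilon H^{n-j}(\mathcal B^j)$, so it is non-zero if
$K^j(Y_\epsilon)\ne0$.

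\medskip\noindent{\bf The product.}
Let $\mathcal A^j$ and $\mathcal Q^j$ be the kernel and image of the restriction
map from $\Omega^j_{X_R}$ to $\Omega^j_{Y_\epsilon}$. Since $\mathcal Y$ is smooth
over $R$ at the generic point of each $D_i$, reduction modulo $\epsilon$ sends
$\mathcal A^j$ into $\Omega^j_{X,Y}$. It therefore induces a map
$\mathcal Q^j\to\Omega^j_X/\Omega^j_{X,Y}$.

Let $\mathcal L^j\subset\mathcal E^j$ be the preimage of
$\bigoplus_i\Omega^j_{D_i,\partial}$. It is locally generated by forms
$$
\epsilon z\,\beta=x_1\cdots x_s\,\beta\qquad\text{and}\qquad
z\prod_{l\ne i}x_l\cdot\beta,
$$
with $\beta$ logarithmic. Using the relation $d\log z=\sum d\log x_l$, we may
assume that $\beta$ does not involve $d\log z$ in the first case, or $d\log x_i$
in the second. All these forms are then regular on $X$. Those of the first kind
restrict to zero on every $D_l$, and those of the second kind on every $D_l$ with
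$l\ne i$. So $\mathcal L^j\subset\mathcal Q^j$, and the resulting map
$\mathcal L^j\to\Omega^j_X/\Omega^j_{X,Y}$ is reduction to
$\bigoplus\Omega^j_{D_i,\partial}$ followed by extension by zero.

The quotient $\mathcal B^j/d\mathcal L^{j-1}$ is the cokernel of (\ref{incl}), so
it has no cohomology. Thus any $\bu\in L^j$ lifts to $H^{n-j}(d\mathcal L^{j-1})$.
Mapping to $H^{n-j}(\mathcal Q^j)$ and applying the connecting map, we get a class
$\tilde u\in H^{N-j}(\mathcal A^j)$. It reduces to $\gamma(\bu)$, and on the
generic fiber it lies in $\gamma(K^j(Y_\epsilon))$. Define $\tilde v$ in the same
way from $\bv\in L^{N-j}$. The wedge product sends
$\mathcal A^j\otimes\mathcal A^{N-j}$ into $\omega_{X_R}(-\mathcal Y)$, because it
does so generically and $\mathcal Y$ is flat. So $\tilde u\cup\tilde v$ lies in
the free $R$-module $H^N(\omega_{X_R}(-\mathcal Y))$. If it vanishes generically
then it vanishes, and so does its reduction $\langle\bu,\bv\rangle_Y$.
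\end{proof}


\section{Differentiating the coefficients}

In this section $X$ and $\OO(1)$ are as in Theorem \ref{step}. We extend the
ground field freely.

Let $Y=\{f=0\}$ be smooth of degree $d$. Let $\PP$ be the bundle of first order
principal parts of $\OO(d)$, twisted by $\OO(-d)$. It is an extension of $\OO_X$
by $\Omega^1_X$ with class $d\cdot c_1(\OO(1))$, so it depends only on $d$ modulo
$p$. The first jet of $f$ gives an exact sequence
\begin{equation}\label{jet}
0\to\OO(-d)\to\PP\to\Omega^1_X(\log Y)\to0,
\end{equation}
whose class we denote by $\xi\in H^1(T_X(-\log Y)(-d))$. For
$h\in H^0(X,\OO(d))$, the class $h\xi$ is, up to sign, the Kodaira--Spencer class
of the first order deformation of $(X,Y)$ given by $f+\epsilon h$. The image of
$\xi$ in $H^1(T_Y(-d))$ is, up to sign, the class of the normal sequence. We write
$\iota$ for contraction.

\begin{lemma}\label{Lie}
Let $Y$ be generic, and let $\mathcal F$ be $B^j_Y$ or $\Omega^j_{X,Y}/B^j_{X,Y}$.
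For every $h$, the Lie derivative
$d\iota_{h\xi}+\iota_{h\xi}d:H^q(\mathcal F)\to H^{q+1}(\mathcal F)$ is zero.
\end{lemma}

\begin{proof}
The deformation $f+\epsilon h$, with $\epsilon^2=0$, is obtained by gluing trivial
deformations along a cocycle of logarithmic vector fields representing $\pm h\xi$.
These act on $\mathcal F$ by Lie derivative. So the map in question is the
obstruction to extending a class over the deformation. Over a dense open subset of
$H^0(X,\OO(d))$, the cohomology of $\mathcal F$ is locally free and commutes with
base change. So every class extends.
\end{proof}

The next identity is linear in the variation of the coefficients, and it takes
place entirely in coherent cohomology.

\begin{prop}\label{relation}
If $Y$ is generic, then $\langle u,v\rangle_Y=0$ for all $u\in K^j(Y)$ and
$v\in K^{N-j}(Y)$.
\end{prop}

\begin{proof}
By Lemma \ref{Lie}, $d\iota_{h\xi}u=0$ in $H^{n-j+1}(B^j_Y)$. So
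$\iota_{h\xi}u\in H^{n-j+1}(\Omega^{j-1}_Y)$ comes from the cohomology of the
sheaf of closed forms. The product of a closed form and an exact form is exact, so
$\iota_{h\xi}u\cup v=0$ in $H^n(\omega_Y)$ by Proposition \ref{basic} (4). Thus
the class $\iota_\xi u\cup v\in H^n(\omega_X|_Y)$ pairs to zero with every $h$. By
Serre duality, it is killed by the connecting map
$\delta:H^n(\omega_X|_Y)\to H^N(\omega_X(-Y))$.

On the other hand, wedge product with $\Omega^j_{X,Y}$ maps the sequence
$0\to\Omega^{N-j}_{X,Y}\to\Omega^{N-j}_X\to\Omega^{N-j}_Y\to0$ to the sequence
defining $\delta$. So $\langle u,v\rangle_Y=\pm\delta(\gamma(u)\cup v)$. The class
$\gamma(u)\cup v$ depends only on the image of $\gamma(u)$ in the cohomology of
$\Omega^j_{X,Y}/\Omega^j_X(-Y)=\Omega_Y^{j-1}(-d)$. By the conormal sequence, this
image is $\pm\iota_\xi u$.
\end{proof}

To make use of this identity, we need to know that $\gamma$ loses no information.

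\begin{prop}\label{inj}
For $d\gg0$ and $Y$ generic of degree $d$, the map
$\gamma:K^j(Y)\to H^{N-j}(\Omega^j_{X,Y})$ is injective for all $j$.
\end{prop}

The proof depends on an estimate that has nothing to do with Frobenius.

\begin{lemma}\label{Mac}
Fix a constant $C$, and let $d\gg0$. Let $Y$ be smooth of degree $d$, let
$2\le a\le N$, and let $0\ne\lambda\in H^{N-a}(\Omega^a_{X,Y})$. Then the classes
$\iota_{h\xi}\lambda$, for $h\in H^0(X,\OO(d))$, span a space of dimension greater
than $Cd$.
\end{lemma}

\begin{proof}
The exterior powers of (\ref{jet}) are exact sequences
$$0\to\Omega_X^{i-1}(\log Y)(-d)\to\bigwedge\nolimits^i\PP\to\Omega^i_X(\log Y)\to0,$$
with connecting maps $\pm\iota_\xi$. For $d\gg0$ we have
$H^q((\bigwedge^i\PP)(-ld))=0$ for all $q<N$ and $l\ge1$. So
$\Lambda=\iota_\xi^a\lambda$ is a non-zero element of $H^N(\OO(-m))$, where
$m=(a+1)d\ge3d$. We view $\Lambda$ as a functional on $M_m$, where
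$M_l=H^0(\omega_X(l))$.

Let $S$ be the homogeneous coordinate ring of the ambient projective space. Choose
$c$, independent of $d$, so that $\PP^\vee(c)$ is globally generated and, for
$l\ge c$, the sheaf $\omega_X(l)$ has no higher cohomology and $M_l=S_{l-c}M_c$.
Since $\Lambda$ is in the image of the connecting map of (\ref{jet}), it is killed
by the jet of $f$. So $\Lambda$ is killed by a base point free system of sections
of $\OO(d+c)$.

Let $\varphi(l)=\dim S_l\Lambda$. Since
$\iota_\xi^{a-1}\iota_{h\xi}\lambda=h\Lambda$, it suffices to rule out
$\varphi(d)\le Cd$. Assume that this inequality holds. Macaulay's theorem
\cite[4.2.10]{BH} says that if $\varphi(d)=\sum_{i}\binom{k_i}{i}$ is the $d$-th
Macaulay representation, then $\varphi(d+t)\le\sum_i\binom{k_i+t}{i+t}$. As
$Cd<\binom{d+2}{2}$, every $k_i$ is $i$ or $i+1$. The terms with $k_i=i+1$ are the
leading ones, so there are at most $2C$ of them. Hence $\varphi(l)=O(d)$ for
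$d\le l\le m$.

Put $l_0=\lfloor d/2N\rfloor$. The number $\varphi(l_0)$ is the rank of the pairing
of $S_{l_0}$ with $S_{m-l_0-c}\otimes M_c$ defined by $\Lambda$. This pairing
factors through $(S_{m-l_0-c}\Lambda)\otimes M_c$, so $\varphi(l_0)=O(d)$. But a
surface imposes at least $\binom{l_0+2}{2}$ conditions on forms of degree $l_0$.
So for $d\gg0$, the forms of degree $l_0$ that kill $\Lambda$ have a common zero
locus of dimension at most one.

Take $N-1$ general such forms, and two general members of the base point free
system above. These are $N+1$ sections $g_i$ that kill $\Lambda$ and have no
common zero on $X$. Their degrees add up to at most $d/2+2d+2c\le m-c$. So their
Koszul complex, twisted by $\omega_X(m)$, is exact and its terms have no higher
cohomology. Thus $M_m=\sum g_iM_{m-\deg g_i}$, and $\Lambda=0$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inj}]
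Apply Proposition \ref{degen} (1) to a union of $d$ generic hyperplane sections,
using (III). We get $\dim K^j(Y)=O(d)$, and hence
$\dim H^{N-j}(B^j_{X,Y})=O(d)$. By (I), the space $K^j(Y)$ injects into
$H^{N-j}(B^j_{X,Y})$. So it suffices to show that
\begin{equation}\label{BtoO}
H^{N-j}(B^j_{X,Y})\to H^{N-j}(\Omega^j_{X,Y})
\end{equation}
is injective. We use descending induction on $j$, the case $j=N$ being clear.

Let $1\le j<N$ and $w\in H^{N-j-1}(\Omega^j_{X,Y}/B^j_{X,Y})$. We show that $w=0$,
which gives the injectivity of (\ref{BtoO}). Let $\lambda$ be the image of $dw$ in
$H^{N-j-1}(\Omega^{j+1}_{X,Y})$. By Lemma \ref{Lie}, every $\iota_{h\xi}\lambda$
dies in $H^{N-j}(\Omega^j_{X,Y}/B^j_{X,Y})$. So these classes all lie in the image
of (\ref{BtoO}), which has dimension $O(d)$. Lemma \ref{Mac} forces $\lambda=0$.
By induction, $dw=0$ already in $H^{N-j-1}(B^{j+1}_{X,Y})$. By Proposition
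\ref{basic} (1), $w$ then comes from $H^{N-j-1}(\Omega^j_{X',Y'})$, which is zero
by (II).
\end{proof}


\section{A term that does not cancel}

Propositions \ref{relation} and \ref{inj} will be played against the following
non-vanishing result.

\begin{Keylemma}\label{key}
Let $X$ be a smooth connected projective variety of dimension $N\ge2$ over an
algebraically closed field $F$ of characteristic $p$. Let $A$ be very ample, and
suppose that generic intersections of two or more members of $|A|$ are ordinary.
Let $T$ be a smooth irreducible variety with a smooth morphism to
$V=H^0(X,A)$, and let $D$ be the corresponding divisor over $F(T)$. Fix
$1\le j\le N-1$, and let $u\in K^j(D)$ and $v\in K^{N-j}(D)$ satisfy
$\gamma(u)\ne0$ and $\gamma(v)\ne0$.

Over $F(T^{N+1})$, let $Y=D_0+\dots+D_N$ be the sum of the $N+1$ pullbacks of $D$,
and let $\bu$ and $\bv$ be the tuples of pullbacks of $u$ and $v$. Then
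$\langle\bu,\bv\rangle_Y\ne0$.
\end{Keylemma}

Before proving the Key Lemma, we explain how it finishes the argument.

\begin{proof}[Proof of Theorem \ref{step}]
Let $a$ be large enough for Proposition \ref{inj} to hold in degree $a$. Put
$A=\OO(a)$ and $V=H^0(X,A)$. Suppose that the generic hypersurface of degree $am$
is not ordinary for infinitely many $m$. By Corollary \ref{defect}, there is one
$j$ such that its spaces $K^j$ and $K^{N-j}$ are both non-zero for infinitely many
$m$.

For such an $m$, let $t_1,\dots,t_m\in V$ and $h\in H^0(X,A^m)$ be independent
generic sections, and let $E_m$ be the field generated over $k$ by their
coefficients. Apply Proposition \ref{degen} with $f=t_1\cdots t_m$. The
hypersurface $Y_\epsilon$ is generic, so Proposition \ref{relation} gives
$\langle L^j,L^{N-j}\rangle=0$. The non-zero space $L^j$ is stable under the
automorphisms of $E_m$ that permute the $t_i$. So it has non-zero projection to
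every $K^j(D_i)$, and it contains a vector with {\it all} entries non-zero. The
same holds for $L^{N-j}$.

Over a dense affine open subset of $V$, the spaces $K^j$ and $K^{N-j}$ form
trivial vector bundles. Let $\mathcal T$ be the variety of triples $(t,u,v)$, with
$t$ in this open set and $u,v$ non-zero vectors in the two fibers. Over a dense
open subset of $V^{N+1}$, the equation $\langle\bu,\bv\rangle=0$ is a closed
condition. It defines a locally closed set $\mathcal Z\subset\mathcal T^{N+1}$. We
have just found points $x_1,\dots,x_m\in\mathcal T(E_m)$, lying over
$t_1,\dots,t_m$, such that any $N+1$ of them form a point of $\mathcal Z$. Also,
for each $i$ and each $w\in V$, there is a $k$-derivation $\partial_{i,w}$ of
$E_m$ with $\partial_{i,w}t_l=\delta_{il}w$. Let $E$ be a non-principal
ultraproduct of the fields $E_m$. Over $E$ we get an {\it infinite} sequence
$x_1,x_2,\dots$, and derivations $\partial_{i,w}$, with the same properties.

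Let $T\subset\mathcal T_E$ be minimal among reduced closed subschemes containing
infinitely many of the $x_i$. Then $T$ is irreducible, and any infinite set of the
$x_i$ lying in $T$ is dense. So $T$ is geometrically integral, and the tuples of
distinct $x_i$ are dense in $T^{N+1}$. Hence the generic point of $T^{N+1}$ lies
in $\mathcal Z$.

We claim that $T\to V_E$ is generically smooth. The equations of $T$ have
coefficients in a subfield $E_0$ that is finitely generated over $k$, and
$\operatorname{Der}_k(E_0,E)$ has finite dimension over $E$. So the restrictions
to $E_0$ of all the $\partial_{i,w}$ are spanned by those with $i$ in some finite
set $I_0$. Choose $i\notin I_0$ such that $x_i$ is a smooth point of $T$. For any
$w$, we can subtract from $\partial_{i,w}$ a combination of derivations with index
in $I_0$ to get a derivation $\partial$ that kills $E_0$. Then $\partial x_i$ is a
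tangent vector to $T$ that maps to $w$. This proves the claim.

Shrink $T$ and pass to $F=\overline E$. The tautological classes $u$ and $v$ on
$T$ are non-zero, so $\gamma(u)$ and $\gamma(v)$ are non-zero by Proposition
\ref{inj}. Key Lemma \ref{key} now says that the generic point of $T^{N+1}$ does
not lie in $\mathcal Z$. This contradiction proves the theorem.
\end{proof}

We turn to the Key Lemma. The idea is to attach to $u$ a single scalar at a point
where $N+1$ of the divisors meet. The product of the scalars for $u$ and $v$ will
be the polar part of $\langle\bu,\bv\rangle_Y$.

\begin{notation}\label{simplicial}
We may assume that all divisors parametrized by $T$ are smooth. Let
$\XX_m\subset X\times T^m$ be the variety of tuples $(P,\tau_1,\dots,\tau_m)$ such
that $P$ lies on the divisor of each $\tau_i$. Since $T\to V$ is smooth, so is
$\XX_1\to X$, and $\XX_m$ is its $m$-th fiber power over $X$.

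Each $\XX_m$ is irreducible. Indeed, let $\tilde X\to X$ be \'etale with
$\tilde X$ integral. Then $\XX_1\times_X\tilde X$ is flat over $T$. Its generic
fiber is irreducible by Bertini's theorem, in the form that a general hyperplane
has irreducible preimage under a map to projective space with image of dimension
at least two \cite[6.3]{Jou}. So $\XX_1\times_X\tilde X$ is irreducible, and
therefore the generic fiber of $\XX_1\to X$ is geometrically irreducible.

Let $Z_m$ be the generic fiber of $\XX_m\to T^m$. Thus $Z_0=X$, $Z_1=D$, and $Z_m$
is a smooth complete intersection of codimension $m$ over $F(T^m)$. Omitting one
$\tau_i$ gives flat maps $Z_{m+1}\to Z_m$, so $Z_\bullet$ is a semi-simplicial
scheme. Put $\rho=N-j$ and
$$\GG_m=\Omega^j_{Z_m}=\bigwedge\nolimits^j\big(\Omega^1_X|_{Z_m}/\langle q_1,\dots,q_m\rangle\big),$$
where $q_i$ is the differential along $X$ of a local equation of the $i$-th
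divisor. Note that $\GG_m=0$ for $m>\rho$.

Fix an affine cover of $X$, and consider the double complex of \v Cech cochains of
the sheaves $B^j_{Z_m}$. Its columns with $m\ge2$ are acyclic, since these $Z_m$
are ordinary. So a cocycle $c_1$ representing $u$ extends to a total cocycle
$(0,c_1,\dots,c_\rho)$ of degree $\rho$. This defines a class
$$c(u)\in\mathbb H^\rho(Z_\bullet,\GG_\bullet).$$
By Proposition \ref{basic} (2), pulling the cocycle back to the divisors $D$ and
$Y$ of the Key Lemma gives $\pm\gamma(u)$ and $\pm\gamma(\bu)$. In particular
$c(u)\ne0$. The last component $c_\rho$ is a \v Cech $0$-cochain. We write $\phi$
for its value on one fixed non-empty member of the cover, viewed as a rational
section of $\GG_\rho$.
\end{notation}

For a finite ordered family $(q_i)_{i\in\Sigma}$ in a vector space $U$, let
$\KK(\Sigma,U)$ be the complex with terms
$$\KK^m(\Sigma,U)=\bigoplus_{J\subset\Sigma,\ |J|=m}\
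\bigwedge\nolimits^j\big(U/\langle q_i: i\in J\rangle\big),$$
whose differential is the alternating sum of the projections. At the generic point
$(P,\tau_0,\dots,\tau_N)$ of $\XX_{N+1}$, the values of $\phi$ on the
$\rho$-element subsets form a cochain of top degree $\rho$ in
$\KK(\{0,\dots,N\},\Omega^1_X\otimes\kappa(P))$. We call $u$ {\bf locally trivial}
if this cochain is a coboundary. We make the same definitions for $v$, with $N-j$
in place of $j$.

The Key Lemma follows at once from the next two lemmas.

\begin{lemma}\label{pole}
If neither $u$ nor $v$ is locally trivial, then $\langle\bu,\bv\rangle_Y\ne0$.
\end{lemma}

\begin{lemma}\label{descent}
If $u$ is locally trivial, then $c(u)=0$.
\end{lemma}

We prove the first now, and the second in the next section.

\begin{proof}[Proof of Lemma \ref{pole}]
The image of $\XX_{N+1}$ in $T^{N+1}$ is a divisor that dominates every product of
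$N$ factors. Let $S$ be the spectrum of the local ring of $T^{N+1}$ at its generic
point, and let $\pi$ be a uniformizer. Over $S$, any $N$ of the $D_i$ meet
transversally. All $N+1$ meet in a single reduced point $P\in X_S$, the generic
point of $\XX_{N+1}$. It is rational over the closed point of $S$, because
$D_1\cap\dots\cap D_N$ is \'etale over $S$ and a general $D_0$ through one of its
points misses the others. Local equations $x_0,\dots,x_N$ of the $D_i$ form a
regular system of parameters of $\OO=\OO_{X_S,P}$. Let $W$ be the punctured
spectrum of $\OO$.

Each $c_m$ involves at most $N$ of the parameters $\tau_i$. So the cocycle pulls
back to a class in $\mathbb H^\rho(X_S,\mathcal R^\bullet)$, where
$\mathcal R^m=\bigoplus_{|J|=m}\Omega^j_{D_J/S}$ for $m\le\rho$. Away from $P$,
the divisor $Y$ has relative normal crossings and $\mathcal R^\bullet$ resolves
$\Omega^j_{X_S,Y}$. We obtain a class
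$\tilde u\in H^\rho(X_S\setminus P,\Omega^j_{X_S,Y})$ extending $\pm\gamma(\bu)$.
Let $u_P$ be its restriction to $W$.

We claim that $u_P\ne0$. The module $\mathcal R^m_P$ has depth $N+1-m$, so the
local cohomology of $\mathcal R^\bullet$ at $P$ vanishes in degrees at most $N$.
Hence $H^\rho(\mathcal R^\bullet_P)$ injects into
$\mathbb H^\rho(W,\mathcal R^\bullet)$. If $u_P=0$, then the cochain given by
$\phi$ is a coboundary in $\mathcal R^\bullet_P$, and so also in its fiber at $P$.
Then $u$ would be locally trivial. In the same way we get a class $\tilde v$ whose
restriction $v_P$ to $W$ is non-zero.

Any $N$ of the forms $q_i=dx_i$ are a basis of $\Omega^1_{X_S/S}$ at $P$, so there
is a relation $\sum\epsilon_iq_i=0$ with units $\epsilon_i$. On $W$, the bundle
$\Omega^1_{X_S/S}(\log Y)$ is generated by the forms $q_i/x_i$. It is therefore the
cokernel $Q$ of
$$(\epsilon_0x_0,\dots,\epsilon_Nx_N):\ \OO\longrightarrow\OO^{N+1}.$$
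This is the Euler sequence. More precisely, $Q$ is obtained by flat base change
from the pullback of $T_{\mathbb P^N}(-1)$ to the punctured affine cone over
$\mathbb P^N_{\mathbb F_p}$. Now $\bigwedge^jT_{\mathbb P^N}$ is a twist of
$\Omega^{N-j}_{\mathbb P^N}$. So by Bott's formula, $H^{N-j}(W,\bigwedge^jQ)$ and
$H^j(W,\bigwedge^{N-j}Q)$ are both modules of length one. Their product is the
base change of the Serre duality pairing
$$H^{N-j}(\mathbb P^N,\Omega^{N-j})\times H^j(\mathbb P^N,\Omega^j)\to
H^N(\mathbb P^N,\Omega^N).$$
It follows that $u_P\cup v_P$ generates the socle of
$H^N(W,\omega_{X_S/S}(-Y))=H^{N+1}_P(\omega_{X_S/S}(-Y))$.

Choose a global section $h$ of $\OO_{X_S}(Y)\cong A^{N+1}$ that does not vanish at
$P$. The class $h\cdot(\tilde u\cup\tilde v)$ lies in
$H^N(X_S\setminus P,\omega_{X_S/S})$. The trace of its restriction to the generic
fiber is an element $\theta$ of the fraction field of $\OO_S$. Modulo $\OO_S$,
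this element is the image of $h\cdot(u_P\cup v_P)$ under the residue map
$$H^{N+1}_P(\omega_{X_S/S})\longrightarrow H^{N+1}_{\{\pi=0\}}(X_S,\omega_{X_S/S})
=\operatorname{Frac}(\OO_S)/\OO_S.$$
The socle is generated by the class of $dx_1\wedge\dots\wedge dx_N/(\pi x_1\cdots x_N)$,
whose residue is $\pm1/\pi$. As $P$ is rational, $\theta$ has a simple pole. But
$\theta$ is, up to sign, the value of $\langle\bu,\bv\rangle_Y$ on $h$. So
$\langle\bu,\bv\rangle_Y\ne0$.
\end{proof}


\section{From local to global triviality}

It remains to prove Lemma \ref{descent}. We need one fact from linear algebra.

\begin{lemma}\label{linear}
Let $\dim U=\delta\ge j$. Suppose that $|\Sigma|\ge\delta$, and that any $\delta$
of the vectors $q_i$ are independent. Then:
\begin{enumerate}
\item $\KK(\Sigma,U)$ has cohomology only in its top degree $\delta-j$.
\item If $|\Sigma|>\delta$, a cochain of top degree is a coboundary as soon as its
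restriction to every subset of size $\delta+1$ is a coboundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Both statements are clear if $\delta=j$. If $|\Sigma|=\delta>j$, then the $q_i$
form a basis, and $\KK(\Sigma,U)$ is a direct sum of augmented cochain complexes
of simplices, so it is acyclic. Otherwise pick $s\in\Sigma$, and induct on
$|\Sigma|$ using the exact sequence
$$0\to\KK(\Sigma\setminus s,\ U/q_s)[-1]\to\KK(\Sigma,U)\to\KK(\Sigma\setminus s,\ U)\to0.$$
This gives (1). For (2), we may assume $|\Sigma|>\delta+1$. By induction, the class
of the cochain vanishes on $\Sigma\setminus s$, so it comes from a class for
$(\Sigma\setminus s,U/q_s)$. For each $J\subset\Sigma\setminus s$ of size $\delta$,
the top cohomology for $(J,U/q_s)$ injects into that for $(J\cup s,U)$, by (1). So
this new class vanishes on every such $J$, and it is zero by induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{descent}]
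Resolve each locally free sheaf $\GG_m$ by its Cousin complex. This is compatible
with flat pullback, so $\mathbb H^*(Z_\bullet,\GG_\bullet)$ is computed by the
double complex
$$C^{m,s}=\bigoplus_{z\in Z_m,\ \operatorname{codim}z=s}H^s_z(\GG_m).$$
We will show that:
\begin{enumerate}
\item[(i)] for $s\ge1$, the row $C^{\bullet,s}$ is exact in degrees $m\le\rho-s$;
\item[(ii)] $\phi\in C^{\rho,0}$ is a coboundary in the row $C^{\bullet,0}$.
\end{enumerate}
By (i), $\mathbb H^\rho(Z_\bullet,\GG_\bullet)$ injects into
$H^\rho(C^{\bullet,0})$. Under this map $c(u)$ goes to the class of $\phi$, so
(ii) gives $c(u)=0$. Note that (i) and (ii) involve only terms with
$m+s\le\rho+1\le N$.

\medskip\noindent{\bf Decomposing the rows.}
Let $z=(P,\tau_1,\dots,\tau_m)$ be a point of $Z_m$. Call $\tau_i$ {\it free} if it
has the largest possible transcendence degree, namely $\dim T-1$, over the field
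generated by $P$ and the other $\tau_l$. Equivalently, omitting $\tau_i$ does not
change the codimension of $z$. By additivity of transcendence degree, inserting or
omitting a free entry does not affect which other entries are free. Omitting all
free entries gives a point $z_0\in Z_{m_0}$ with no free entries, which we call
the {\it core} of $z$. The differential of a row only inserts free entries. So
each row is a direct sum of complexes indexed by cores.

Fix a core $z_0$ of codimension $s$, with $m_0+s\le\rho$, and let $\kappa$ be its
residue field. Let $\Theta$ be the pullback of $\XX_1\to X$ to $\kappa$, and let
$U=\Omega^1_{Z_{m_0}}\otimes\kappa$, of dimension $N-m_0$. Then $\Theta$ is smooth
over $\kappa$. Taking the differential of the equation gives a map
$q:\Theta\to U$, which is smooth because $A$ is very ample and $T\to V$ is smooth.

For $m=m_0+\ell\le N-s$, the closure of $z_0$ has dimension at least $\ell$, so it
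meets $\ell$ generic divisors. A point $z\in Z_m$ with core $z_0$ is therefore the
same as a choice of positions for $\ell$ free entries, together with a generic
point of $\Theta^\ell$. We call such a choice of positions a {\it word} of length
$m$. For this $z$ we have
$$H^s_z(\GG_m)=H^s_{z_0}(\OO)\otimes_{\OO_{z_0}}\GG_{m,z}.$$
The second factor is flat over $\OO_{z_0}$, and the first is a union of modules of
finite length. So to prove exactness we may replace the first factor by $\kappa$,
and then extend scalars to $\bar\kappa$. A cochain is now a collection $\psi$,
indexed by words $w$, of rational sections $\psi(w)$ of
$$\bigwedge\nolimits^jU_w\quad\text{on }\Theta^\ell,\qquad\text{where }
U_w=U/\langle q(\tau_1),\dots,q(\tau_\ell)\rangle$$
and $\tau_1,\dots,\tau_\ell$ are the free entries of $w$. The differential is the
alternating sum over omissions of free entries. For $s=0$, the only core is the
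generic point of $X$.

\medskip\noindent{\bf Proof of (i).}
Let $\psi$ be a cocycle of degree $m$. Choose a set $\Sigma$ of $N+1$ points of
$\Theta(\bar\kappa)$ that are general with respect to $\psi$. Form the double
complex $\mathcal M$ whose column indexed by a word $w$ is $\KK(\Sigma,U_w)$, taken
over the ring of rational functions on $\Theta^\ell$, and whose other differential
is the one above. By Lemma \ref{linear} (1), every column has cohomology only in
total degree
$$(m_0+\ell)+(N-m_0-\ell-j)=\rho.$$
So the total complex is exact in degrees less than $\rho$.

Place a subset $J\subset\Sigma$ in front of a word $w$, with $|J|+|w|=m$, and
evaluate $\psi$ there. These values $\psi(J,w)$ form a total cocycle $\tilde\psi$
of $\mathcal M$, whose component with $J=\emptyset$ is $\psi$. Projection to the
component $J=\emptyset$ is a map of complexes. So $\psi$ is a coboundary whenever
$\tilde\psi$ is. This is always the case for $m<\rho$, which proves (i).

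\medskip\noindent{\bf Proof of (ii).}
Now $s=m_0=0$, $m=\rho$ and $\psi=\phi$. For each $\ell\le\rho$, restricting to the
sub-tuples of a generic $(\tau_1,\dots,\tau_\ell)$ gives a map from the total
complex of $\mathcal M$ to
$$\KK_\ell=\KK(\Sigma\cup\{\tau_1,\dots,\tau_\ell\},U).$$
Since $u$ is locally trivial, $\phi$ gives a coboundary on a dense open set of
$(N+1)$-tuples in $\Theta$. As $\Sigma$ is general, Lemma \ref{linear} (2) shows
that the image of $\tilde\phi$ in every $\KK_\ell$ is a coboundary. This remains
true when $\tilde\phi$ is changed by a coboundary.

Suppose we have changed $\tilde\phi$ so that its components in the columns
$0,\dots,\ell-1$ vanish. Its image in $\KK_\ell$ then lies in the subcomplex
indexed by the sets containing all the $\tau_i$. This subcomplex is the $\ell$-th
column. The quotient is filtered by base changes of earlier columns, so it has no
cohomology in degree $\rho-1$. Hence the $\ell$-th component of $\tilde\phi$ is a
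coboundary within its column, and we can remove it without changing the earlier
components. After the step $\ell=\rho$, nothing remains. So $\tilde\phi$ is a
coboundary, and therefore so is $\phi$.

This completes the proof of Lemma \ref{descent}, and with it the proofs of Key
Lemma \ref{key} and Theorem \ref{main}.
\end{proof}


\section{Low degrees}

We close by noting that some lower bound on the degree is needed in Corollary
\ref{Bertini}, even for a very ample line bundle.

\begin{example}
Let $p=2$, and let $X\subset\mathbb P^3$ be the Fermat cubic surface. It is a
blow-up of $\mathbb P^2$ at six points, so it is ordinary. Its equation lies in the
ideal generated by the squares of the variables, and hence so does the equation of
every plane section. The Hasse invariant of a plane cubic in characteristic two is
the coefficient of $xyz$. So {\it no} smooth hyperplane section of $X$ is ordinary.
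\end{example}

Our argument gives no value for $d_0$ in Theorem \ref{main}; in particular, the
passage to an infinite sequence in Section 6 is not effective. This leaves a
natural question: {\it can $d_0$ be bounded in terms of the Hilbert polynomial of
$(X,A)$ alone, independently of $p$?} We do not know the answer.

\end{document}
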